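\documentclass[12pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Con}{\mathbf{Con}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Topological Triviality and Whitney's Condition (A)}
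\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer a question of Thom by constructing a complex algebraic stratification which is locally topologically trivial but violates Whitney's Condition (A). There are only two strata, namely the smooth and singular loci of a normal variety. The trivialization is ambient, commutes with a linear retraction, and is smooth away from the singular locus. The proof combines (a) a degeneration with topologically invisible critical points, due to Corr\^ea, Koll\'ar, Schreieder and Wang, with (b) a cone construction in which a general change of retraction removes those critical points. We also show that Condition (A) does follow from triviality with respect to every holomorphic retraction.

\medskip\noindent
{\bf Mathematics Subject Classification:} 32S15, 32S60, 14B05, 57R80.
\end{abstract}

\section*{Introduction}

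There are two classical ways of saying that a singular space looks the same at all points of a submanifold. One may ask that the space be locally homeomorphic to a product, or one may constrain the limits of its tangent spaces. The foundational work of Whitney \cite{whitney}, Thom \cite{thom} and Mather \cite{mather} shows that suitable constraints of the second kind produce homeomorphisms of the first. Over the complex numbers it is reasonable to hope for implications in the opposite direction, since a degeneration of tangent spaces usually creates vanishing cycles, which topology can detect. The most modest hope of this sort concerns the weaker of Whitney's two conditions.

\subsection*{Whitney's Condition (A)}
Let $X$ be a complex analytic subset of an affine space, and let $Y\subset X$ be a complex submanifold. The pair $(X_\reg,Y)$ satisfies {\bf Condition (A)} at $y\in Y$ if every limit of tangent spaces $T_{x_i}X$, taken along smooth points $x_i\to y$, contains $T_yY$. The standard example of failure is the umbrella $x^2=tz^2$, with $Y$ the $t$-axis. The function $t$ is critical on the umbrella along the punctured $z$-axis, so the tangent planes there all equal $\{t=0\}$. This failure is topologically visible: the umbrella has one local branch at the origin and two at the other points of $Y$.

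Thom asked whether failure is always visible (see Trotman's survey \cite{trotman}):
\begin{quote}
{\em Does every locally topologically trivial complex analytic stratification satisfy Condition (A)?}
\end{quote}
The answer is yes for families of isolated hypersurface singularities. There, triviality forces the Milnor number to be constant, and Condition (A) follows from a theorem of L\^e and Saito \cite{lesaito}. The corresponding question for Whitney's stronger Condition (B) was answered negatively by Brian\c{c}on and Speder \cite{bs}. Their examples are families of isolated hypersurface singularities, so they do satisfy Condition (A).

\subsection*{Invisible Singularities}
Corr\^ea, Koll\'ar, Schreieder and Wang \cite{cksw} recently found projective morphisms $t:E\to U$, from a smooth variety to a curve, which have critical points although each fiber is homotopy equivalent to a tube around it. The critical locus $\Sigma$ has positive dimension, and the vanishing cycles form a local system on $\Sigma$ without any homology.

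It is tempting to replace each fiber of $t$ by the affine cone over it. Condition (A) then fails along the curve of vertices, for the same reason as in the umbrella. But this family is not topologically trivial over $U$, because its critical points are still visible locally. One can try to repair it by changing the projection from $t$ to $t+\lambda$, with $\lambda$ a linear form. On the natural resolution of the cone, the critical points of $t+\lambda$ which lie over the origin are the zeros of $\lambda$ on $\Sigma$, and a linear form always has such zeros.

\subsection*{This Paper}
We remove this obstruction by taking the cones over the fibers of $E\times\PP^{m-1}\to U$ in the Segre embedding, with $m>\dim\Sigma$. The resulting variety is resolved by a vector bundle of rank $m$ over $E$. A linear form now gives a section of the dual bundle, and a general one has no zeros on $\Sigma$. Thus $t+\lambda$ becomes a submersion on the resolution, while $dt$ remains a limit of conormal vectors. This leads to our main result.

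\begin{theorem*}
For every $d\geq 9$ there is a $d$-dimensional germ of algebraic variety $X\subset\CC\times\CC^n$ at the origin, containing the line $Y=\CC\times\{0\}$, with the following properties.
\begin{enumerate}
\item $X$ is normal, has rational singularities, and is normally flat along $Y$. The line $Y$ is its singular locus, and also the set of points at which it is not a topological manifold.
\item For a general linear retraction $\rho$ onto $Y$, the family $\rho:X\to Y$ consists of normal isolated singularities and is topologically trivial. The trivialization is a homeomorphism of the ambient space which commutes with $\rho$, fixes $Y$, and is a $C^\infty$ diffeomorphism away from $Y$.
\item The pair $(X-Y,Y)$ violates Condition (A) at the origin.
\end{enumerate}
\end{theorem*}

Thus Thom's question has a negative answer even when the stratification is the coarsest one possible and the trivialization is required to respect a holomorphic retraction. Two further results show how much must be added to the hypothesis. For any fixed $k$, it does not help to assume that general linear sections through $Y$ of codimension at most $k$ are trivial as well (Corollary \ref{cor:sections}). On the other hand, it suffices to assume triviality for {\em every} holomorphic retraction (Theorem \ref{thm:all}). Our examples have large codimension, and we do not settle the question for hypersurfaces with non-isolated singularities.

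\subsection*{Related Work}
L\^e and Teissier \cite{leteissier} characterized Whitney stratifications by the topological triviality of the space together with that of its general plane sections in all dimensions. Brian\c{c}on, Maisonobe and Merle \cite{bmm} deduced Thom's relative condition $(a_f)$ from stratified local triviality, taking Condition (A) as a hypothesis. Fern\'andez de Bobadilla \cite{bobadilla} showed that several other expected consequences of topological triviality fail for non-isolated hypersurface singularities. To our knowledge, no trivial family of isolated singularities violating Condition (A) was previously known.

The degeneration in Section \ref{sec:invisible}, including both the bielliptic family and the blowup which makes its fibers simply connected, is taken from \cite{cksw}. We reprove the properties that we need. Our use of the h-cobordism theorem follows L\^e and Ramanujam \cite{leram}. For families of functions, the passage from constant topological type to triviality is due to Timourian \cite{timourian} and King \cite{king}. The version in Section \ref{sec:collars} is an engulfing argument in the manner of Brown \cite{brown}, and is close to the criteria of Meigniez \cite{meigniez} for a submersion to be a bundle. Theorem \ref{thm:all} is a short consequence of a known index formula for vanishing cycles. The new ingredient is the cone construction of Section \ref{sec:cones}, together with its change of retraction.

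\subsection*{Outline}
Section \ref{sec:prelim} fixes definitions, and Section \ref{sec:invisible} describes the invisible degeneration. In Section \ref{sec:collars} we prove a criterion for topological triviality. We apply it to cones in Section \ref{sec:cones}, which contains the central argument. The main theorem is assembled in Section \ref{sec:example}, and Section \ref{sec:retractions} examines the dependence on the retraction.

\section{Conormal Spaces and Trivial Families}\label{sec:prelim}

Homology has integer coefficients throughout. Let $X$ be a pure dimensional analytic subset of an open set in $\CC^N$, let $Y\subset X$ be a complex submanifold, and fix $y\in Y$. The {\bf conormal space} $\Con(X)\subset T^*\CC^N$ is the closure, over that open set, of
\[
\{(x,\xi)\mid x\in X_\reg \text{ and } \xi|_{T_xX}=0\}.
\]
Condition (A) holds at $y$ if and only if each $\xi$ with $(y,\xi)\in\Con(X)$ vanishes on $T_yY$.

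\begin{definition}\label{def:trivial}
A {\bf retraction} at $y$ is a holomorphic germ $\rho:(\CC^N,y)\to(Y,y)$ which is the identity on $Y$. We call $X$ {\bf $\rho$-trivial} at $y$ if there is a germ of homeomorphism
\[
\Phi:\big(Y\times\rho^{-1}(y),(y,y)\big)\longrightarrow(\CC^N,y)
\]
which satisfies $\rho\,\Phi(c,z)=c$ and $\Phi(c,y)=c$, and which carries $Y\times(X\cap\rho^{-1}(y))$ onto $X$.
\end{definition}

Let $B_r$ be the closed ball of radius $r$ about the origin. Suppose that an algebraic set has an isolated singularity at the origin. A {\bf Milnor radius} for it is a number $r>0$ such that it is smooth in $B_r-\{0\}$ and transverse to $\partial B_s$ for all $0<s\leq r$. All sufficiently small $r$ have this property \cite[\S2]{milnorsing}. We also need the following standard fact.

\begin{lemma}\label{lem:tube}
Let $M$ be a compact semialgebraic set, and let $f:M\to[0,r]$ be a continuous semialgebraic function which is a locally trivial fibration over $(0,r]$. Then the inclusion $f^{-1}(0)\hookrightarrow M$ is a homotopy equivalence.
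\end{lemma}
\begin{proof}
The sets $f^{-1}[0,s]$ with $s>0$ are deformation retracts of $M$, and they form a basis of neighbourhoods of $f^{-1}(0)$. A triangulation of the pair $(M,f^{-1}(0))$ provides a second basis, whose members deformation retract onto $f^{-1}(0)$. Interleaving the two bases shows that the inclusion is bijective on all homotopy groups.
\end{proof}

\section{An Invisible Degeneration}\label{sec:invisible}

Given a space with a map $t$ to $\CC$, we use the subscripts $c$ and $D$ for the preimages of a point $c$ and of a subset $D$. The construction in this section comes from \cite{cksw}.

\begin{proposition}\label{prop:E}
There are a Zariski neighbourhood $U$ of $0$ in $\CC$, a smooth irreducible variety $E$ of dimension $6$, and a projective surjection $t:E\to U$, such that:
\begin{enumerate}[\rm(E1)]
\item the critical locus $\Sigma$ of $t$ is a nonempty surface contained in $E_0$;
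\item every fiber $E_c$ is connected and simply connected;
\item for each closed disc $D\subset U$ centred at $0$ and each $c\in D$, the inclusion $E_c\hookrightarrow E_D$ is an isomorphism on homology; and
\item $H^0(E,\cO_E)=\cO(U)$, and $H^i(E,\cO_E)=0$ for $i>0$.
\end{enumerate}
\end{proposition}

We begin with the smooth surface
\[
W=\{y^2z=x^3+tz^3\}\subset\PP^2\times\CC .
\]
The only critical point of $t$ on $W$ is the cusp of $W_0$. Set $\zeta=e^{2\pi i/6}$, and let $\gamma$ be the automorphism $[x:y:z]\mapsto[\zeta^2x:\zeta^3y:z]$ of $W$ over $\CC$. Let $\tau$ be translation by $1/6$ on the elliptic curve $A=\CC/(\ZZ+i\ZZ)$. The group of order six generated by $(\gamma,\tau)$ acts freely on $W\times A$, so
\[
S:=(W\times A)/\langle(\gamma,\tau)\rangle
\]
is a smooth threefold, projective over $\CC$. The critical locus of $t$ on $S$ is an elliptic curve $Z\subset S_0$.

\begin{lemma}\label{lem:S}
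For each closed disc $D$ centred at $0$ and each $c\in D$, we have $H_*(S_D,S_c)=0$.
\end{lemma}
\begin{proof}
For $c=0$, apply Lemma \ref{lem:tube} to $|t|$, which is a fibration away from $0$ by Ehresmann's theorem. The same argument gives $W_D\simeq W_0$, and $W_0$ is homeomorphic to a $2$-sphere.

Now let $c\neq0$. The fundamental classes of $W_c$ and $W_0$ have the same nonzero image in $H_2(\PP^2)$, so they agree in $H_2(W_D)\cong\ZZ$. Hence $H_q(W_D,W_c)$ vanishes for $q\neq2$, and
\[
H_2(W_D,W_c)\cong H_1(W_c)\cong\ZZ^2
\]
equivariantly for $\gamma$. Since $\gamma$ multiplies the holomorphic form $dx/y$ by $\zeta^{-1}$, its eigenvalues on this lattice are $\zeta^{\pm1}$. Thus $\det(\gamma-1)=|\zeta-1|^2=1$, and $\gamma-1$ is invertible over $\ZZ$.

The pair $(S_D,S_c)$ is a bundle over the torus $A/\langle\tau\rangle$ with fiber $(W_D,W_c)$. Its monodromies along the two standard loops are $\gamma^{\pm1}$ and the identity. The homology of the torus with coefficients in the local system $H_2(W_D,W_c)$ is computed by the Koszul complex of the operators $\gamma^{\pm1}-1$ and $0$. This complex is acyclic because the first operator is invertible. The Leray--Serre spectral sequence completes the proof.
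\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:E}]
Embed $S$ in some $\CC\times\PP^M$ over $\CC$, with $M\geq 6$. The secant variety of the surface $S_0$ has dimension at most $5$. Its Zariski tangent spaces have dimension $2$ away from $Z$ and dimension $3$ along $Z$, so they sweep out a subset of $\PP^M$ of dimension at most $4$. A general linear projection therefore embeds the scheme $S_0$ in $\PP^5$. By properness, it induces a closed embedding of $S_U$ in $P:=U\times\PP^5$ for some Zariski neighbourhood $U$ of $0$. Let $b:E\to P$ be the blowup along $S_U$. Its exceptional divisor $R$ is a $\PP^2$-bundle over $S_U$.

Away from $R$, the function $t$ is a submersion. A point of $R$ is a pair $(q,\nu)$, where $\nu$ is a line in the normal space to $S$ at $q$, and the image of $db$ at this point is $T_qS+\nu$. So $(q,\nu)$ is critical precisely when $q\in Z$ and $dt$ vanishes on $\nu$. Thus $\Sigma$ is a $\PP^1$-bundle over $Z$, which proves (E1).

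Blowing up a smooth centre does not change the fundamental group. Hence $E_D$ is simply connected, and so is $E_c$ for $c\neq0$, since it is the blowup of $\PP^5$ along $S_c$. Lemma \ref{lem:tube} gives $E_0\simeq E_D$, and (E2) follows.

For (E3), note that $b$ is a relative homeomorphism of compact triangulable pairs, both over $c$ and over $D$. Therefore
\[
H_*(E_c,R_c)\cong H_*(P_c,S_c)\quad\text{and}\quad H_*(E_D,R_D)\cong H_*(P_D,S_D).
\]
By Lemma \ref{lem:S} and the five lemma, inclusion identifies the two right-hand groups. Lemma \ref{lem:S} and the Leray--Hirsch theorem show that $R_c\hookrightarrow R_D$ is also an isomorphism on homology. A second use of the five lemma gives (E3). Finally, (E4) holds because $\mathbf{R}b_*\cO_E=\cO_P$ and $U$ is affine.
\end{proof}

All four properties survive if $U$ is replaced by a smaller Zariski neighbourhood of $0$.

\section{Families of Open Collars}\label{sec:collars}

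A submanifold $P$ of a smooth manifold $M$ with boundary is {\em neat} if $\partial P=P\cap\partial M$ and $P$ is transverse to $\partial M$.

\begin{definition}
Suppose that $\partial M$ is compact and that $P\subset M$ is a neat submanifold which is closed as a subset. The pair $(M,P)$ is an {\bf open collar} if it is diffeomorphic to $(\partial M,\partial P)\times[0,\infty)$.
\end{definition}

The next result says that a family of open collars is automatically trivial. No uniformity in the parameter is assumed, and this is why it can apply when Whitney's conditions fail. Let $B\subset\CC^n$ be a closed ball about the origin, put $B^*=B-\{0\}$, and let $\Delta\subset\CC$ be an open disc about $0$.

\begin{proposition}\label{prop:collar}
Let $P\subset\Delta\times B^*$ be a neat submanifold which is closed as a subset, and assume that the projection $p$ to $\Delta$ restricts to submersions on $P$ and on $\partial P$. Suppose that $(B^*,P_c)$ is an open collar for every $c\in\Delta$. Then for each closed square $Q\subset\Delta$ centred at $0$, there is a homeomorphism $\Phi$ of $Q\times B$ which commutes with $p$, fixes $Q\times\{0\}$, restricts to a diffeomorphism of $Q\times B^*$, and carries $Q\times P_0$ onto $P_Q$.
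\end{proposition}
\begin{proof}
Put $M=Q\times B^*$. Call a vector field on $M$ {\em admissible} if it is tangent both to the fibers of $p$ and to $P$. By the submersion hypothesis, the pair $(M,P_Q)$ is a product over $Q$ near each of its points. We may therefore construct admissible fields locally and patch them with partitions of unity. In particular, there is one which points inwards along $Q\times\partial B$. After rescaling, its flow gives an embedding
\[
\kappa:Q\times\partial B\times[0,1]\longrightarrow M
\]
over $Q$ with $\kappa^{-1}(P)=\partial P_Q\times[0,1]$. Let $N_\alpha$ and $N_\alpha^\circ$ be the images of $Q\times\partial B\times[0,\alpha]$ and $Q\times\partial B\times[0,\alpha)$. Write $G$ for the group of compactly supported diffeomorphisms of $M$ which commute with $p$ and preserve $P_Q$.

\smallskip\noindent{\bf Step 1.} {\em Let $K\subset M$ be compact, let $0<\alpha<\beta\leq1$, and let $c\in Q$. There is a compactly supported admissible field, vanishing on $N_\alpha$, whose time-one flow carries $K\cap p^{-1}(c')$ into $N_\beta^\circ$ for all $c'$ near $c$.}

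Removing $N_\alpha^\circ$ from the fiber over $c$ does not change the diffeomorphism type of the pair $(B^*,P_c)$. What remains is therefore an open collar; let $s\in[0,\infty)$ be its collar coordinate. The part of $K$ in this open collar lies in some $\{s\leq s_1\}$, while some $\{s\leq s_0\}$ with $0<s_0<s_1$ lies in $N_\beta^\circ$. Choose $f\geq0$ with compact support in $(0,\infty)$ and large on $[s_0,s_1]$. The time-one flow of $-f(s)\,\partial_s$ then carries $K\cap p^{-1}(c)$ into $N_\beta^\circ$. Extend this field to an admissible one with compact support in $M-N_\alpha$. Since $K$ is compact and $N_\beta^\circ$ is open, the conclusion persists for $c'$ near $c$.

\smallskip\noindent{\bf Step 2.} {\em Let $K,\alpha,\beta$ be as above and let $\Pi\subset Q$ be a compact polyhedron. Some $h\in G$ is the identity on $N_\alpha$ and carries $K\cap p^{-1}(\Pi)$ into $N_\beta^\circ$.}

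We use induction on $k=\dim\Pi$, starting from the empty polyhedron. Choose $\alpha'$ with $\alpha<\alpha'<\beta$. By Step 1, we may triangulate $\Pi$ so finely that each $k$-simplex $\sigma$ has a compactly supported admissible field $v_\sigma$, vanishing on $N_\alpha$, whose time-one flow carries $K\cap p^{-1}(\sigma)$ into $N_{\alpha'}^\circ$. Let $K'$ be the union of $K$ and the supports of all the $v_\sigma$.

Apply the inductive hypothesis to $K',\alpha',\beta$ and the $(k-1)$-skeleton of $\Pi$. We obtain $g\in G$ which is the identity on $N_{\alpha'}$ and carries the part of $K'$ over this skeleton into $N_\beta^\circ$. By compactness, $g$ carries $K'\cap p^{-1}(O)$ into $N_\beta^\circ$ for some open neighbourhood $O$ of the skeleton.

The compact sets $\sigma-O$ are pairwise disjoint. Choose smooth functions $\chi_\sigma$ on $Q$, with disjoint supports, such that $\chi_\sigma=1$ on $\sigma-O$. Let $\psi\in G$ be the time-one flow of $\sum_\sigma(\chi_\sigma\circ p)\,v_\sigma$. This field is supported in $K'$, so $\psi(K')=K'$. Now put $h=g\circ\psi$, which is the identity on $N_\alpha$. A point of $K$ over $O$ is sent by $\psi$ into $K'\cap p^{-1}(O)$, and then by $g$ into $N_\beta^\circ$. A point of $K$ over $\Pi-O$ lies over some $\sigma-O$. It is sent by $\psi$ into $N_{\alpha'}$, where $g$ is the identity. This completes the induction.

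\smallskip\noindent{\bf Step 3.}
Choose compact sets $K_1\subset K_2\subset\cdots$ whose interiors cover $M$, and numbers $0<\beta_0<\beta_1<\cdots$ tending to $1$. Start with $h_0=\mathrm{id}$. Step 2 with $\Pi=Q$ provides, successively, maps $h_i=g_i\circ h_{i-1}$ in $G$ such that $g_i$ is the identity on $N_{\beta_{i-1}}$ and $h_i(K_i)\subset N_{\beta_i}^\circ$. For $j\geq i$ we have $h_j=h_i$ on $h_i^{-1}(N_{\beta_i})$, and this set contains $K_i$. Hence the $h_i$ converge to a diffeomorphism
\[
(M,P_Q)\longrightarrow(N_1^\circ,P\cap N_1^\circ)\cong(Q\times\partial B,\partial P_Q)\times[0,1)
\]
over $Q$. By Ehresmann's theorem, the compact pair $(Q\times\partial B,\partial P_Q)$ is a product over $Q$. So the same holds for $(M,P_Q)$, and we obtain a diffeomorphism $\Phi:Q\times(B^*,P_0)\to(M,P_Q)$ over $Q$.

Extend $\Phi$ by the identity on $Q\times\{0\}$. A sequence in $M$ converges to $(c,0)$ if and only if it leaves every compact subset of $M$ and its image under $p$ converges to $c$. Both properties are preserved by $\Phi$ and by $\Phi^{-1}$, so the extension is a homeomorphism.
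\end{proof}

To recognize open collars, we will use two theorems of differential topology.
\begin{enumerate}[(H1)]
\item {\em The h-cobordism theorem} \cite[Theorem 9.1]{milnorh}. Let $T$ be a compact smooth cobordism of dimension at least $6$ between $L$ and $L'$. If all three are connected and simply connected and $H_*(T,L)=0$, then $T$ is diffeomorphic to $L\times[0,1]$.
\item {\em Concordance implies isotopy} \cite{hudson}. Let $L$ and $F$ be closed manifolds with $\dim F-\dim L\geq3$. Let $j:L\times[0,1]\to F\times[0,1]$ be a neat embedding which sends $L\times\{i\}$ into $F\times\{i\}$ for $i=0,1$. Then a diffeomorphism of $F\times[0,1]$, fixing $F\times\{0\}$, carries $j$ to the product of $j|_{L\times\{0\}}$ with the identity of $[0,1]$.
\end{enumerate}

\section{Cones and Tilted Retractions}\label{sec:cones}

Fix $t:E\to U$ as in Proposition \ref{prop:E}. We write $(t,a)$ for the coordinates on $U\times\CC^n$, and identify $E$ with the zero section of any vector bundle over it.

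\begin{definition}\label{def:contractible}
Let $V\subset E\times\CC^n$ be an algebraic vector subbundle of rank $m\geq3$, with $n\geq m+7$, and consider the proper map
\[
\pi:V\longrightarrow U\times\CC^n,\qquad (e,v)\longmapsto(t(e),v).
\]
We call $V$ {\bf conical} if $\pi$ restricts to a closed embedding of $V-E$ in $U\times(\CC^n-\{0\})$. In that case, its {\bf cone} is the variety $X=\pi(V)$.
\end{definition}

For the rest of this section, $V$ is conical with cone $X$, and $Y=U\times\{0\}$. Thus $\pi^{-1}(Y)=E$, and $X-Y\cong V-E$ is smooth of dimension $m+6$.

\begin{proposition}\label{prop:notA}
The pair $(X-Y,Y)$ violates Condition (A) at the origin.
\end{proposition}
\begin{proof}
Choose $e\in\Sigma$ and a nonzero $v\in V_e$. The function $t\circ\pi$ factors through the projection $V\to E$, so its differential vanishes at $(e,sv)$ for every $s\in\CC$. Consequently, the tangent spaces of $X$ at the smooth points $(0,sv)$, for $s\neq0$, lie in the hyperplane $\{dt=0\}$. These points tend to the origin with $s$, and the hyperplane does not contain $T_0Y$.
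\end{proof}

Every linear retraction onto $Y$ has the form $\rho=t+\lambda(a)$ for a linear form $\lambda$ on $\CC^n$. Call $\lambda$ {\bf transverse} if $\lambda|_{V_e}\neq0$ for all $e\in\Sigma$. The pairs $(e,\lambda)$ with $e\in\Sigma$ and $\lambda|_{V_e}=0$ form a variety of dimension $2+n-m<n$. Hence a general $\lambda$ is transverse.

\begin{theorem}\label{thm:trivial}
If $\lambda$ is transverse and $\rho=t+\lambda$, then $X$ is $\rho$-trivial at the origin, by a homeomorphism which is a diffeomorphism away from $Y$.
\end{theorem}
\begin{proof}
We use $(\rho,a)$ as coordinates on $\CC\times\CC^n$, so that $Y$ is still given by $a=0$. Write $X_c\subset\CC^n$ for the fiber of $\rho|_X$ over $c$. Note that $\rho\circ\pi$ agrees with $t$ on $E$, so $\pi^{-1}(c,0)=E_c$.

\smallskip\noindent{\bf Step 1: the resolution is a trivial family.}
The function $\rho\circ\pi$ has no critical point on $E_0$. Indeed, at $e\in E_0-\Sigma$ its derivative along $E$ is $dt\neq0$, while at $e\in\Sigma$ its derivative along the fiber $V_e$ is $\lambda|_{V_e}\neq0$. Since $\pi$ is proper, $\rho\circ\pi$ is a submersion on $\pi^{-1}(\Omega)$ for some neighbourhood $\Omega\subset U\times\CC^n$ of the origin. In particular, each $X_c$ is smooth in $\Omega-Y$.

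Choose a Milnor radius $\epsilon$ for $X_0$ with $\{0\}\times B_\epsilon\subset\Omega$. Next choose a closed disc $D\subset U$ centred at $0$, so small that $D\times B_\epsilon\subset\Omega$ and that $X_c$ is transverse to $\partial B_\epsilon$ for all $c\in D$. Put
\[
M=\pi^{-1}(D\times B_\epsilon),\qquad M_c(r)=\pi^{-1}(\{c\}\times B_r),\qquad L_c(r)=X_c\cap\partial B_r .
\]
By Ehresmann's theorem for manifolds with boundary, $M\to D$ is a trivial smooth bundle. Therefore each inclusion $M_c(\epsilon)\hookrightarrow M$ is a homotopy equivalence, and there are diffeomorphisms
\begin{equation}\label{eq:ehresmann}
M_c(\epsilon)\cong M_0(\epsilon)\qquad\text{and}\qquad L_c(\epsilon)\cong L_0(\epsilon).
\end{equation}

Now fix $c\in D$ and a Milnor radius $\delta<\epsilon$ for $X_c$. We will show that the cobordism
\[
T=X_c\cap\{\delta\leq|a|\leq\epsilon\}
\]
between $L_c(\delta)$ and $L_c(\epsilon)$ is a product.

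\smallskip\noindent{\bf Step 2: homology.}
Lemma \ref{lem:tube}, applied to $|a|\circ\pi$, shows that the inclusions
\begin{equation}\label{eq:spines}
E_0\hookrightarrow M_0(\epsilon)\qquad\text{and}\qquad E_c\hookrightarrow M_c(\delta)
\end{equation}
are homotopy equivalences. Consider the following commuting diagram of inclusions:
\[
\begin{array}{ccccc}
E_0&\longrightarrow&E_D&\longleftarrow&E_c\\[2pt]
\downarrow&&\downarrow&&\downarrow\\[2pt]
M_0(\epsilon)&\longrightarrow&M&\longleftarrow&M_c(\epsilon).
\end{array}
\]
The horizontal arrows are isomorphisms on homology, by (E3) and Step 1. So is the left vertical arrow, by \eqref{eq:spines}. It follows that the middle vertical arrow, and then the right one, are isomorphisms on homology too. Combining this with the second equivalence in \eqref{eq:spines} gives $H_*(M_c(\epsilon),M_c(\delta))=0$. Since $\pi$ is an isomorphism away from $E$, excision yields
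\[
H_*(T,L_c(\delta))=0 .
\]

\smallskip\noindent{\bf Step 3: fundamental groups.}
By (E2), \eqref{eq:ehresmann} and \eqref{eq:spines}, the manifolds $M_c(\delta)$, $M_c(\epsilon)$ and $M_0(\epsilon)$ are connected and simply connected. The analytic subsets $E_c$ and $E_0$ have complex codimension $m\geq2$ in them. By general position, the complements
\[
M_c(\delta)-E_c,\qquad M_c(\epsilon)-E_c,\qquad M_0(\epsilon)-E_0
\]
are also connected and simply connected. By the choice of Milnor radii, these complements deformation retract onto $L_c(\delta)$, $T$ and $L_0(\epsilon)$ respectively. The last of these is diffeomorphic to $L_c(\epsilon)$ by \eqref{eq:ehresmann}.

\smallskip\noindent{\bf Step 4: conclusion.}
The real dimension of $T$ is $2(m+5)$, so (H1) shows that $T$ is a product. Its real codimension in the shell $\{\delta\leq|a|\leq\epsilon\}$ is $2(n-m-5)\geq4$. By (H2), the pair formed by this shell and $T$ is a product as well. Since $\delta$ is a Milnor radius, the pair $(B_\delta-\{0\},\,X_c\cap B_\delta-\{0\})$ is an open collar \cite[\S2]{milnorsing}. Gluing the two along $\partial B_\delta$, we find that
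\[
\big(B_\epsilon-\{0\},\ X_c\cap B_\epsilon-\{0\}\big)
\]
is an open collar. This holds for every $c\in D$. Now apply Proposition \ref{prop:collar}, with $\Delta$ the interior of $D$ and $P=X\cap\big(\Delta\times(B_\epsilon-\{0\})\big)$.
\end{proof}

\section{The Counterexample}\label{sec:example}

It remains to exhibit conical bundles and to examine the singularities of their cones. Let $\cL$ be an ample line bundle on $E$. After replacing it by a power, we may assume that:
\begin{itemize}
\item $\cL$ is very ample over $U$;
\item the ring $\bigoplus_{k\geq0}H^0(E,\cL^k)$ is generated in degree one over $H^0(E,\cO_E)=\cO(U)$; and
\item $H^i(E,\cL^k)=0$ for all $i,k\geq1$.
\end{itemize}
Choose generators $s_1,\dots,s_N$ of the $\cO(U)$-module $H^0(E,\cL)$, with $N\geq7$. They embed $E$ in $U\times\PP^{N-1}$, and $\cL^{-1}$ in $E\times\CC^N$. For $m\geq3$, set $n=Nm$ and
\begin{equation}\label{eq:V}
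V=(\cL^{-1})^{\oplus m}\subset E\times\CC^{n}.
\end{equation}
We regard $\CC^n$ as the space of $N\times m$ matrices. Then $\pi$ identifies $V-E$ with the variety of pairs $(c,a)$ such that $a$ has rank one and its column space, viewed as a point of $\PP^{N-1}$, lies in $E_c$. This variety is closed in $U\times(\CC^n-\{0\})$, and $n\geq 7m\geq m+7$. So $V$ is conical.

\begin{theorem}\label{thm:main}
The cone $X$ of the bundle \eqref{eq:V} has dimension $d=m+6$, and its germ at the origin has all three properties listed in the main theorem.
\end{theorem}
\begin{proof}
Property (3) is Proposition \ref{prop:notA}, and the triviality asserted in (2) is Theorem \ref{thm:trivial}. For the algebraic assertions, we use the decomposition
\[
H^i(V,\cO_V)=\bigoplus_{k\geq0}H^i(E,\cL^k)\otimes\Sym^k\CC^m .
\]
For $i=0$, this graded ring is generated over $\cO(U)$ by its part of degree one, and hence by the matrix entries of $a$. So it is the coordinate ring of $X$. Since $V$ is smooth and irreducible, $X$ is normal. For $i>0$, every summand vanishes, by (E4) and the choice of $\cL$. As $X$ is affine and $\pi$ is a resolution, $X$ has rational singularities.

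If $I$ is the ideal of $Y$ in $X$, then $I^k/I^{k+1}$ is the summand of degree $k$ in the coordinate ring. This is a torsion-free $\cO(U)$-module, and therefore flat. Thus $X$ is normally flat along $Y$.

Rational singularities are Cohen--Macaulay, so the Cartier divisors $X_c$ are Cohen--Macaulay too. Near the origin they are smooth away from $Y$, by Step 1 in the proof of Theorem \ref{thm:trivial}. They are therefore normal by Serre's criterion.

Finally, we keep the notation of that proof. The set $E_0$ has real codimension at least $6$ in $M_0(\epsilon)$, so
\[
H_2(L_0(\epsilon))\cong H_2(M_0(\epsilon)-E_0)\cong H_2(M_0(\epsilon))\cong H_2(E_0).
\]
The last group is nonzero, because $E_0$ is projective of positive dimension. Near the origin, $X$ is homeomorphic to the product of $\CC$ with the cone over $L_0(\epsilon)$. Hence, for each $y\in Y$ near the origin,
\[
H_5(X,X-\{y\})\cong H_2(L_0(\epsilon))\neq0 .
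\]
Since $2d>5$, the space $X$ is not a topological manifold at $y$. It is smooth away from $Y$, so (1) follows.
\end{proof}

By increasing $m$, we can make any prescribed number of general sections trivial too.

\begin{corollary}\label{cor:sections}
Let $k\geq1$, and take $m\geq k+5$ in \eqref{eq:V}. For a general linear subspace $H\subset\CC^n$ of codimension $j\leq k$, the section $X\cap(\CC\times H)$ is $\rho$-trivial at the origin for a general linear retraction $\rho$ onto $Y$. Nevertheless, both $X$ and this section violate Condition (A) there.
\end{corollary}
\begin{proof}
Write $H$ as the common kernel of $j$ linear forms. For fixed $e\in E_0$, the $j$-tuples whose restrictions to $V_e$ are linearly dependent have codimension $m-j+1\geq6$. Since $\dim E_0=5$, a general tuple is independent on every $V_e$ with $e\in E_0$. After shrinking $U$, the intersection $V\cap(E\times H)$ is therefore a subbundle of $E\times H$ of rank $m-j\geq5$. It is conical, and its cone is $X\cap(U\times H)$. Now apply Theorem \ref{thm:trivial} and Proposition \ref{prop:notA}.
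\end{proof}

\begin{remark}
The bound $d\geq9$ comes from the degeneration that we chose for ease of verification. Section \ref{sec:cones} uses only (E2), (E3), the fact that $\Sigma$ is a nonempty subset of $E_0$, the inequalities $m\geq2$ and $m>\dim\Sigma$, and the dimension hypotheses of (H1) and (H2). In \cite{cksw} one finds a homotopy fiber bundle over a curve with simply connected fibers, whose total space is a smooth fivefold and whose critical locus is a curve. Using it with $m=2$ gives a trivial family violating Condition (A) whose total space has dimension $7$. We do not know the smallest possible dimension.
\end{remark}

\section{Varying the Retraction}\label{sec:retractions}

Our variety $X$ is trivial for a general linear retraction, but not for the retraction $t$. Indeed, $t$ has critical points on $X-Y$ arbitrarily close to the origin. By a theorem of A'Campo \cite{acampo}, the Milnor fiber at a critical point of a holomorphic function on a manifold is never acyclic. In this section we show that every counterexample to Thom's question must depend on the retraction in a similar way.

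We use the following facts about a perverse sheaf $\cF$ of $\QQ$-vector spaces on an open subset of $\CC^N$; see \cite{ms} for an account. The characteristic cycle of $\cF$ is an effective cycle, supported on a conic Lagrangian analytic set $\Lambda\subset T^*\CC^N$. Let $g$ be holomorphic with $g(0)=0$, and suppose that $(0,dg_0)$ is an isolated point of the intersection of $\Lambda$ with the graph of $dg$. Then the Euler characteristic of the stalk at $0$ of the vanishing cycle complex $\phi_g\cF$ equals, up to sign, the local intersection number of the characteristic cycle with that graph (\cite[Proposition 7.7.1]{ginsburg}, \cite[Theorem 4.5]{sabbah}). In particular, this stalk is nonzero. Moreover, the shifted functor $\phi_g[-1]$ commutes with perverse cohomology.

\begin{theorem}\label{thm:all}
Let $X$ be a pure dimensional analytic subset of an open set in $\CC^N$, let $Y\subset X$ be a complex submanifold, and let $y\in Y$. If $X$ is $\rho$-trivial at $y$ for every holomorphic retraction $\rho$, then $(X_\reg,Y)$ satisfies Condition (A) at $y$.
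\end{theorem}
\begin{proof}
Assume that $y=0$, and suppose that $(0,\xi)\in\Con(X)$ with $\xi|_{T_0Y}\neq0$. Let $\cF$ be the perverse cohomology sheaf of $\QQ_X$ in degree $\dim X$, extended by zero. On $X_\reg$ it is a shifted constant sheaf of rank one, so the support $\Lambda$ of its characteristic cycle contains $\Con(X)$.

Let $\mathcal{Q}$ be the space of quadratic forms on $\CC^N$. For $x\neq0$, the linear map $q\mapsto dq_x$ from $\mathcal{Q}$ to $T_x^*\CC^N$ is surjective. Since $\dim\Lambda=N$, the analytic set
\[
\{(x,\eta,q)\mid (x,\eta)\in\Lambda,\ x\neq0,\ \eta=\xi+dq_x\}
\]
has dimension at most $\dim\mathcal{Q}$. By Sard's theorem, applied to its strata, its fiber over almost every $q$ is countable. Fix such a $q$ and put $g=\xi+q$. The graph of $dg$ meets $\Lambda$ in a countable analytic set, so $(0,\xi)$ is an isolated point of this intersection. It follows that $\phi_g\cF$ is nonzero at $0$. Hence $\phi_g\QQ_X$ does not vanish on any neighbourhood of $0$.

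On the other hand, $dg_0=\xi$ is nonzero on $T_0Y$. So $g|_Y$ is the first member of a coordinate system on $Y$. Extending the other coordinates holomorphically to $\CC^N$ produces a retraction $\rho$ whose first component is $g$. Since $X$ is $\rho$-trivial, the function $g|_X$ is topologically the projection of a product near $0$. Thus $\phi_g\QQ_X$ vanishes near $0$, which is a contradiction.
\end{proof}

Applying Theorem \ref{thm:all} to the closure of each stratum gives a corrected form of the implication that Thom asked about. A complex analytic stratification satisfies Condition (A) provided that, at each point of each stratum, it is topologically trivial with respect to all holomorphic retractions onto that stratum. By Theorem \ref{thm:main}, triviality for general linear retractions is not enough.

\end{document}
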